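\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\def\cat{{\rm CAT}$(0)$ }
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\Si{\Sigma}
\def\G{\Gamma}
\def\g{\gamma}
\def\e{\varepsilon}
\def\ssm{\smallsetminus}
\def\<{\langle}
\def\>{\rangle}
\def\Mod{{\rm Mod}}

\begin{document}

\title[Finite-index subgroups of mapping class groups]
{Actions of finite-index subgroups of mapping class groups on CAT$(0)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is a constant $c>0$ such that every subgroup of finite index in the mapping class group of a closed orientable surface of genus $g$ fixes a point whenever it acts by isometries on a complete \cat space of dimension less than $cg$. The bound does not depend on the index, the action need not be semisimple, and the linear order of growth is optimal.
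\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be the closed orientable surface of genus $g$. Bridson \cite[Theorem D]{B1}, \cite{B2} proved that every semisimple action of $\Mod(S_g)$ on a complete \cat space of dimension less than $g$ has a fixed point. He applies Helly's theorem to the Lickorish generators, so his argument is tied to the full group. For a subgroup of index $m$, inducing the action only handles dimensions less than $g/m$. We remove both the dependence on the index and the hypothesis of semisimplicity.

\begin{thmA}\label{A}
There is a constant $c>0$ with the following property. Let $S$ be a compact orientable surface of genus $g$ with at most two boundary components, and let $\G<\Mod(S)$ have finite index. Then every action of $\G$ by isometries on a complete \cat space of dimension less than $cg$ has a fixed point.
\end{thmA}

Dimension means covering dimension, as in \cite{B1}. For $g\ge2$, no subgroup of finite index fixes a point in the Weil--Petersson completion of Teichm\"uller space, which has dimension $6g-6$. So Theorem \ref{A} is optimal up to the value of $c$. We do not determine the best constant. Ours is small, and for $\G=\Mod(S_g)$ acting semisimply Bridson's bound is better.

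In place of generators we use an expansion property, which is inherited by all subgroups of finite index. Let $\Si_n$ be the double cover of a round disc branched over $n$ points of the horizontal diameter. It has genus $\lfloor (n-1)/2\rfloor$, and one or two boundary circles according as $n$ is odd or even. Let $a_i$ be the preimage of the segment from the top of the disc to the $i$th point. For $\emptyset\ne I\subset[1,n]$, cutting along the arcs $a_j$ with $j\notin I$ gives a copy $\Si_I$ of $\Si_{|I|}$, and $G_I=\Mod(\Si_I)$ is the stabilizer of these arcs in $G_n=\Mod(\Si_n)$. In a unitary representation, write $P_I$ for the projection onto the $G_I$-fixed vectors. Put
$$\theta_n=\sup\|P_{[1,n-1]}P_{[2,n]}-P_{[1,n]}\|,$$
the supremum being over all unitary representations of $G_n$.

\begin{thmA}\label{B}
There is $c>0$ such that $\theta_n\le e^{-cn}$ for all large $n$.
\end{thmA}

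The proof needs the following qualitative statement.

\begin{thmA}\label{C}
For each $b\geq 0$, the mapping class group of a compact orientable surface with $b$ boundary components and sufficiently large genus has Kazhdan's property {\rm(T)}.
\end{thmA}

Yang \cite{Y} has announced property (T) for closed surfaces of genus at least $5$; see the account in \cite{CFS}. (An older preprint \cite{An} asserts the contrary.) We claim no priority for Theorem \ref{C}, but we need surfaces with boundary, so we give an independent proof. Property (T) provides fixed points in trees and Hilbert spaces. It does not do so even in $2$-dimensional \cat spaces, as lattices in ${\rm SL}_3(\mathbb Q_p)$ show.

Sections \ref{s:av} to \ref{s:B} contain the proofs of Theorems \ref{C} and \ref{B}. They use holomorphic maps to Hilbert space, as in the work of Korevaar--Schoen and Mok on K\"ahler groups, and a quantitative form of the Hodge index argument in Nori's weak Lefschetz theorem \cite{No}. Sections \ref{s:blow} to \ref{s:A} deduce Theorem \ref{A}. The main step is a nonlinear version of Garland's method and Oppenheim's trickling-down theorem \cite{Op}, in which each passage to a link uses up one dimension of the space; compare \cite{IN}. The final step plays commuting subgroups against each other, in the spirit of Bridson's Bootstrap Lemma.

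\smallskip\noindent{\em Conventions.} Mapping classes fix boundaries and punctures pointwise, and isotopies of arcs fix endpoints. For a subsurface $Y$ we also write $\Mod(Y)$ for its image in the ambient group, and $P_Y$ for the projection onto its fixed vectors. The Dehn twist in $\g$ is $T_\g$, and $\<\,,\>$ is the real part of the inner product. The letters $c,C$ denote positive constants that may change from line to line. We use freely the change of coordinates principle and the fact that mapping class groups are perfect in genus at least $3$ \cite{FM}.

\section{Averaging over subsurfaces}\label{s:av}

The braid group lifts to $G_n$ and carries each increasing subsequence of $(a_1,\dots,a_n)$ to any other of the same length. If $I$ is an interval, we shrink $\Si_I$ to the preimage of a thin disc around the corresponding branch points. Thus $G_I$ and $G_J$ commute when $I,J$ are disjoint intervals.

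Let $a$ be a non-separating arc in a compact connected surface $\Si$, and let $s$ be even. An {\em $s$-block} for $a$ is a subsurface $I\cong\Si_s$ such that $a\cap I$ is one arc joining the two boundary circles of $I$ and $\Si\ssm(a\cup I)$ is connected. The pairs $(a,I)$ with given endpoints form one orbit under $\Mod(\Si)$.

Suppose that $\Si$ has genus at least $10s$. Then we can embed $\Si_{4s}$ so that $(a,I)=(a_1,\Si_{[1,s]})$. A {\em partner} of $(a,I)$ is an image of $(a_{s+1},\Si_{[s+1,2s]})$ under $\Mod(\Si\ssm(a\cup I))$.

Let $u$ be a unit vector in a unitary representation of $\Mod(\Si)$, fixed by $\Mod(\Si\ssm a)$. Write $u_{ga}=gu$ and $w=P_Iu$. Note that $w$ is fixed by $\Mod(\Si\ssm(a\cup I))$.

Take $s=4r+2$. In $I$ choose curves $\g_1,\dots,\g_{2r}$ and $\xi_1,\dots,\xi_{2r}$ that are disjoint from $a$ and from each other, except that $\g_j$ meets each of $a$ and $\xi_j$ once. For an $r$-element set $A\subset[1,2r]$ put $g_A=\prod_{j\in A}T_{\g_j}$.

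\begin{lemma}[Averaging Lemma]\label{l:av}
Let $\e=2^{1-r/2}$ and $\kappa=\<u_{a_1},u_{a_2}\>$.
\begin{enumerate}
\item The average of the vectors $g_Au$ is within $\e$ of $w$.
\item $\kappa\le\|w\|^2\le\kappa+\e^2/2$, and $\|w-P_Ju_{a'}\|\le\e$ for each partner $(a',J)$.
\item If a curve $\g$ misses $I$ and meets $a$ once, and $\Si\ssm(a\cup I\cup\g)$ is connected, then $\|T_\g w-w\|\le2\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $\phi(s)=\|P_Iu\|^2$ is the same for all $s$-blocks, and $\phi(2s)\le\phi(s)$. Let $w'=P_{[s+1,2s]}u_{a_{s+1}}$. The groups of the two blocks commute, and each fixes the arc belonging to the other, so $\<w,w'\>=\kappa$. Since $w$ and $w'$ both project to $P_{[1,2s]}u$,
\begin{equation}\label{e:half}
\phi(2s)\le\|(w+w')/2\|^2=(\phi(s)+\kappa)/2.
\end{equation}

If $A\ne A'$, choose $j\in A\ssm A'$ and $j'\in A'\ssm A$. Then $\xi_j$ meets $g_Aa$ once and misses $g_{A'}a$, and the reverse holds for $\xi_{j'}$. The complement of $a$ and all the chosen curves is connected and has genus more than $2s$. So we can enlarge $\xi_j$ and $\xi_{j'}$ to disjoint $2s$-blocks $J$ and $J'$ for these two arcs, each missing the other arc. Hence
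$$\<g_Au,g_{A'}u\>=\<P_Jg_Au,P_{J'}g_{A'}u\>\le\phi(2s).$$
There are at least $2^r$ sets $A$, so the average $\bar u$ satisfies $\|\bar u\|^2\le2^{-r}+\phi(2s)$. As $P_I\bar u=w$, this proves (1) and gives $\phi(s)\le2^{-r}+\phi(2s)$. With \eqref{e:half} we get $\phi(s)-\kappa\le2^{1-r}$, which proves (2).

In (3), $\g$ becomes a non-separating arc in $\Si\ssm(a\cup I)$. By change of coordinates some partner $(a',J)$ misses it, and then $T_\g$ fixes $P_Ju_{a'}$.
\end{proof}

\begin{lemma}\label{l:gen}
Let $\alpha$ be a union of disjoint arcs $\alpha_i$ in a compact surface $W$, with $W\ssm\alpha$ connected of genus at least $3$. For each $i$ let $\g_i$ be a curve that meets $\alpha$ only once, on $\alpha_i$, with $W\ssm(\alpha\cup\g_i)$ connected. Then $\Mod(W\ssm\alpha)$ and the $T_{\g_i}$ generate $\Mod(W)$.
\end{lemma}

\begin{proof}
By induction we may assume there is one arc. The arcs $\alpha$ and $T_{\g_1}\alpha$ span an edge in the disordered arc complex of Harr, Vistrup and Wahl. This complex is connected in genus at least $2$, and $\Mod(W)$ is transitive on its vertices and on its edges \cite[\S2]{HVW}.
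\end{proof}

\section{Holomorphic maps and Theorem C}\label{s:T}

Property (T) passes to perfect central extensions \cite[1.7.11]{BHV}. So it suffices to treat $G=\Mod(S)$, where $S$ has genus $g$ and $b$ punctures. Constants in this section depend only on $b$.

\subsection{Dehn twists in affine actions}
Let $G$ act by affine isometries on a complex Hilbert space $\mathcal H$. For a subsurface $W$ put $\delta_W(x)^2=\sum\|sx-x\|^2$, summed over a finite generating set of $\Mod(W)$ chosen once for each topological type. For $\g\in G$ put
$$Q_\g(x)=\sum_{k\ge1}k^{-2}\|\g^kx-x\|^2\asymp\int_{-\pi}^{\pi}|\vartheta|^{-1}dm(\vartheta),$$
where $m$ is the spectral measure of $\g x-x$ for the linear part of $\g$. Call $\g$ {\em tame} if this is finite. By Cauchy--Schwarz, for every vector $t$,
\begin{equation}\label{e:cs}
\<t,\g x-x\>^2\le C\,\|t\|\,\|\g t-t\|\,Q_\g(x).
\end{equation}

\begin{lemma}\label{l:tame}
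If $T$ is a boundary twist of a subsurface $W$ of genus at least $3$, then $Q_T\le C_W\delta_W^2$. Hence, for large $g$, all roots of multitwists are tame.
\end{lemma}

\begin{proof}
As in \cite[Theorem B]{B1}, we use that $T$ is central in $\Mod(W)$ and is a product of commutators there. Its spectral subspaces are invariant, so we treat them separately. At $\vartheta=0$, $T$ translates by an invariant vector. Pairing with that vector gives a homomorphism $\Mod(W)\to\R$, so the vector is zero.

On $\eta\le\pm\vartheta\le\pi/2$, with $\eta>0$, the twist has a unique fixed point. It is fixed by $\Mod(W)$, and we take it as origin. The function $h\mapsto{\rm Im}(hx,x)$ is additive on a product $hh'$ up to an error $\|hx-x\|\,\|h'x-x\|$. So $|{\rm Im}(Tx,x)|\le C_W\delta_W(x)^2$, and the left side is comparable to $\int|\vartheta|^{-1}dm$ over this range. Let $\eta\to0$. The range $|\vartheta|>\pi/2$ is trivial. Finally, tameness passes to commuting products and to roots.
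\end{proof}

Consider the complement of a normal crossing divisor in a projective manifold, with a complete K\"ahler metric of Poincar\'e type. Suppose its fundamental group maps to $G$ with tame meridians $\g_j$. Then there is an equivariant map of finite energy to $\mathcal H$. Indeed, in boundary coordinates $z_j=e^{2\pi i(s_j+iy_j)}$, take
\begin{equation}\label{e:model}
F=\int\prod_j\frac1{y_j}\chi\Big(\frac{s_j-t_j}{y_j}\Big)\cdot\Big(\prod_j\g_j^{\lfloor t_j\rfloor}\Big)x\ dt,
\end{equation}
where $\chi$ is a bump function of integral $1$ on $[-1,1]$. On a fundamental domain, $\|F-x\|^2$ and $|dF|^2$ are at most $C\sum_jy_j^{-1}\sum_{|k|\le y_j+2}\|\g_j^kx-x\|^2$. This is integrable against $\prod y_j^{-2}dy_j$. Now patch with a partition of unity.

For a punctured Riemann surface $R$ of this kind put $\tau(R)=\int F^*\Omega$, where $\Omega$ is the K\"ahler form of $\mathcal H$ and $F$ has finite energy. Two choices of $F$ differ by a section of finite energy, which is a limit in energy of compactly supported sections by Hardy's inequality. So $\tau(R)$ is independent of $F$, by Stokes. It is additive when surfaces are glued along punctures, as one sees by using \eqref{e:model} on both sides. For closed $R$ it is the value of a class in $H^2(G;\R)$. For holomorphic $F$ it is the area.

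\subsection{A holomorphic map}
Suppose that $G$ does not have (T). By Shalom's theorem \cite[3.2.1]{BHV} it has an affine action without almost fixed points. Apply the above to a finite manifold cover of moduli space, whose meridians are roots of multitwists. The form $dF$ is not an $L^2$-limit of exact forms, so its harmonic part is non-zero. On a complete K\"ahler manifold the type components of an $L^2$ harmonic form are closed.

Conjugate $\mathcal H$ if necessary, integrate the $(1,0)$-part, and induce up to $G$. We obtain a new affine action of $G$ and a non-constant equivariant holomorphic map $f$ from Teichm\"uller space to $\mathcal H$. Its derivative is locally square integrable in the charts of the Deligne--Mumford compactification, because the Poincar\'e form dominates smooth forms.

Fix a graph $\Theta\subset S$ consisting of two vertices joined by $21$ edges, embedded as the spine of $\Si_{21}$, and one further edge to each puncture. Its regular neighbourhood $Y$ has genus $10$ and one boundary circle. With the extra edges placed side by side, the Humphries generators $s_i$ of $\Mod(Y)$ \cite[\S4.4]{FM} are twists in boundary curves of neighbourhoods of subgraphs $\Theta_i$ containing both main vertices. Use these generators for $\delta_Y$, and put
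$$N=\inf_x\delta_Y(x).$$

Let $Z$ be either $S$ or a connected essential subsurface containing $Y$ whose complement is connected and has positive genus. Cap its boundary circles with punctured discs, giving a surface of genus $h$ with $M$ punctures in all. Project $\mathcal H$ orthogonally onto the vectors fixed by the twists in $\partial Z$. These twists are tame, so they act trivially in the resulting affine action of $\Mod(Z)$.

The projection of $f$ is therefore single-valued in the plumbing coordinates of $\partial Z$. It has square integrable derivative, so it extends across the locus where $\partial Z$ is pinched. Restriction gives an equivariant holomorphic map $f_Z$ on the Teichm\"uller space of the capped surface. Its derivative is again locally square integrable, by the submean inequality in the transverse coordinates. Let $\omega=f_Z^*\Omega$, a form on $\mathcal M_{h,M}$.

\begin{lemma}\label{l:area}
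Let $R\to\mathcal M_{h,M}$ be an algebraic curve of finite $\omega$-area. Suppose that its completion meets the boundary in $k$ points, each a transverse collision of exactly two marked points. Then
$$\int_R\omega\le CN^2\Big(|\deg\lambda|+\sum_i|\deg\psi_i|+Mk\Big),$$
where $\lambda$ is the Hodge class and the $\psi_i$ are the cotangent classes.
\end{lemma}

\begin{proof}
Let $W$ be a subsurface of the capped surface with genus $6$, one boundary circle and at most two punctures. Viewed in $S$, it can be moved into $Y$, so $\inf\delta_W\le CN$. The twist around two punctures is a product of commutators in such a $\Mod(W)$. It therefore bounds a surface of fixed type, for which $|\tau|\le CN^2$ by Lemma \ref{l:tame} and \eqref{e:model}.

Cap $R$ with $k$ conjugates of these surfaces. This changes each degree by $O(k)$. By Harer \cite{Ha}, $\lambda$ and the $\psi_i$ form a basis of the second real cohomology in genus at least $5$, with or without boundary. So each coefficient of the class $\tau$ is its value on a fixed cycle in some $\Mod(W)$, and is $O(N^2)$.
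\end{proof}

Let $B$ be a general complete intersection curve in the Satake compactification of $\mathcal M_h$. It avoids the boundary and the curves with automorphisms. It thus carries a smooth family $\mathcal C\to B$, whose monodromy is all of $\Mod(S_h)$ by the Lefschetz theorem. Embed $\mathcal C$ in a projective space, and let $\eta$ be the Fubini--Study form, scaled so that the fibres have area $1$.

We apply Lemma \ref{l:area} to two families of curves in the $M$-fold fibre power of $\mathcal C$. In each, almost every member has finite area by Fubini. If one marked point moves in a fibre, the area is at most $C(M+1)^2N^2$. Averaging over fibre products of $M$ general hyperplane sections gives
\begin{equation}\label{e:hor}
\int\omega\wedge\eta_1\wedge\dots\wedge\eta_M\le C(M+1)^3N^2.
\end{equation}
The integrand dominates the squared derivative of $f_Z$ in the direction $\eta$-orthogonal to the fibres.

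If $N=0$, these estimates for $Z=S$ and all general $B$ show that $f$ is constant. So to prove Theorem \ref{C} it remains to show that $N=0$ when $g$ is large.

\subsection{The proof that $N=0$}
Fix a large $r$, let $s=4r+2$, and let $g\ge Cr$. Choose disjoint $s$-blocks $I_e$, one for each edge $e$ of $\Theta$, with $I_e$ missing the other edges and with $S\ssm(\Theta\cup\bigcup I_e)$ connected of genus at least $10s$. Let $\g_{e,j}\subset I_e$ be the curves of Section \ref{s:av}, and let $Z$ be a regular neighbourhood of $\Theta\cup\bigcup\g_{e,j}$.

The capped surface has genus $h$ independent of $r$, and $M=O(r)$. In it, the curves $\g_{e,j}$ for fixed $e$ are parallel, with one puncture between each and the next. We use the projected action of $\Mod(Z)$.

\smallskip\noindent{\em Claim. Some point $x$ is moved at most $r^CN$ by each $s_i$ and each $T_{\g_{e,j}}$.}

The family $\mathcal C$ does not depend on $r$. Call a configuration of $M$ points in a fibre {\em spaced} if they are at least $r^{-C}$ apart. By the area bound on fibres and the Cauchy estimate, a path of spaced configurations of polynomial length in $r$ moves $f_Z$ by at most $r^CN$.

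Let $x$ be the value of $f_Z$ at a spaced configuration $p$ in which the punctures lie evenly across the annuli containing the $\g_{e,j}$. Pushing a puncture round its annulus moves $x$ by at most $r^CN$. This leaves a fixed finite list of twists, the $s_i$ and $T_{\g_{e,1}}$. Represent each by a fixed diffeomorphism $\varphi$ supported away from $p$, and by a loop in $B$.

Horizontal transport preserves area on the fibres. So, by \eqref{e:hor} and Fubini, after a small perturbation of the loops and their base point, there is a spaced configuration $q$ whose transport round each loop moves $f_Z$ by at most $r^CN$. Move from $p$ to $q$, transport round the loop, follow an isotopy from the holonomy to $\varphi$, and return from $\varphi(q)$ to $p$ along the image of the first path. The three vertical paths can be taken spaced and of polynomial length. The whole loop represents the twist, and the Claim follows.

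\smallskip
Let $(v_i)$ be the element of least norm in the closure of $\{(s_iy-y)_i\mid y\in\mathcal H\}$. By uniqueness each $v_i$ is fixed by $\Mod(S\ssm Y)$. Also $N^2=\sum\|v_i\|^2=\sum\<v_i,s_iy-y\>$ for all $y$, and this remains true in the projected action.

Let $g=\prod_eg_{A(e)}$, with the sets $A(e)$ chosen independently at random, and take $y=g^{-1}x$. For each $i$ write $g=g'g''$, where $g'$ involves the edges of $\Theta_i$ and $g''$ the others. As $g''$ commutes with $s_i$,
$$N^2=\sum_i\E\,\<t_i,\ s_ig'^{-1}x-g'^{-1}x\>,\qquad t_i=\E\,g''v_i.$$
By Lemma \ref{l:av}(1), applied to one edge at a time, $t_i$ is within $C\e N$ of $w_i=\prod_{e\not\subset\Theta_i}P_{I_e}v_i$.

Cut $S$ along $\Theta_i$ and remove the blocks just used. What remains of the other edges is a system of arcs with connected complement. Enclose these arcs and the boundary in a subsurface $W$ of bounded type to which Lemma \ref{l:gen} applies. Each generator in that lemma either fixes $w_i$ or, by Lemma \ref{l:av}(3), moves it by at most $2\e N$. Since $s_i$ is a boundary twist of $W$, we get $\|s_it_i-t_i\|\le C\e N$.

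By the Claim and Lemma \ref{l:tame}, $Q_{s_i}(g'^{-1}x)\le r^CN^2$. So \eqref{e:cs} gives $N^2\le r^C\e^{1/2}N^2$. As $\e=2^{1-r/2}$, this forces $N=0$ for large $r$. Theorem \ref{C} is proved. \hfill$\square$

\section{The Hodge index theorem and Theorem B}\label{s:B}

We return to the notation $\Si,a,I,u,w,\e$ of Section \ref{s:av}. Here $\Si$ has large genus $h$ and at most three boundary circles.

\begin{lemma}\label{l:small}
For each $k$ there is $C_k$ with the following property. Suppose $s\le h/C_k$, and let $\Theta\subset\Si$ be a graph with at most $k$ edges that meets $a\cup\partial I$ in at most $k$ points. If $Y$ is a regular neighbourhood of $\Theta\cup\partial\Si$, then $\|w-P_Yw\|\le C_k\e$.
\end{lemma}

\begin{proof}
The graph cuts $\Si\ssm(a\cup I)$ into boundedly many pieces, so one has genus more than $2s$. Choose a non-separating $J\cong\Si_s$ in it. Join its boundary circles to the endpoints of $a_{s+1}$ by disjoint arcs that cross $\Theta$ a bounded number of times. This gives a partner $(a',J)$.

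Enclose $Y$, $\partial J$ and the two arcs in a connected $W\subset\Si\ssm J$ of bounded type, adding enough handles for Theorem \ref{C} to apply. By Lemmas \ref{l:av}(3) and \ref{l:gen}, a fixed generating set of $\Mod(W)$ moves $P_Ju_{a'}$ by at most $2\e$. Now use property (T) and Lemma \ref{l:av}(2).
\end{proof}

\begin{lemma}\label{l:hodge}
Let $R=\bigcup R_i$ be a simple normal crossing divisor in a smooth projective surface. Let $\mathcal V$ be a flat Hilbert bundle on its complement with no non-zero flat section. Let $f_i$ be a flat section over $N_i\ssm R$, where $N_i$ is a tubular neighbourhood of $R_i$. Then
$$\sum_iR_i^2\,\|f_i\|^2+2\sum_{i<j}\ \sum_{x\in R_i\cap R_j}\<f_i,f_j\>_x\le0.$$
\end{lemma}

\begin{proof}
Represent the class of $R_i$ by a closed real $(1,1)$-form $\omega_i$ supported in $N_i$. Then $\omega=\sum f_i\omega_i$ is closed, and the left side is $\int\<\omega\wedge\omega\>$. By Stokes this is unchanged if we replace $\omega$ by $\omega'=\omega+i\partial\bar\partial\varphi$, with $\varphi$ a compactly supported section.

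Use a complete K\"ahler metric of Poincar\'e type, for which $\omega\in L^2$. Pointwise, $\<\omega'\wedge\omega'\>=(|\Lambda\omega'|^2-|\omega'|^2)\,{\rm vol}$. By completeness, $L^2$ harmonic sections are flat, hence zero. So the Laplacian has dense range, and $\Lambda\omega'$ can be made arbitrarily small in $L^2$.
\end{proof}

\begin{proposition}\label{p:arc}
Suppose that $a$ joins distinct boundary circles and that the representation has no invariant vectors. Then $\|w\|\le e^{-ch}$ for a suitable $s$ comparable to $h$. In particular $\kappa\le e^{-2ch}$.
\end{proposition}

\begin{proof}
We take $s$ as large as Lemma \ref{l:small} allows for the absolute constant $k$ that appears below. That lemma with $\Theta=\emptyset$ lets us assume that the boundary twists act trivially. So we replace the boundary circles by punctures $p,q$ (the ends of $a$) and possibly $q'$. The group is the product of the stabilizer of $a$ and the normal subgroup $K$ that pushes $p$. Hence the projection of $u$ to the $K$-fixed vectors is invariant, so it is zero. We may thus assume that $K$ has no fixed vectors.

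Let $m=2h+1$, or $m=2h+2$ if $q'$ is present. Let $U$ be the set of $(t,x)\in\mathbb C^2$ such that $x,t^2,t^4,\dots,t^{2m}$ are distinct. A point of the double cover $y^2=\prod_{i=1}^m(x-t^{2i})$ determines a hyperelliptic curve, marked by $p=(x,y)$ and by the points at infinity. The monodromy contains $K$. Pushing the associated flat bundle down to $U$ gives a bundle $\mathcal V$ with no flat sections.

Complete $\mathbb C^2$ to the Hirzebruch surface in which $Z=\{x=\infty\}$ has $Z^2=-2m$. The curves $x=t^{2i}$ miss $Z$. Blow up so that the fibre $t=0$ becomes a chain $F_0,\dots,F_{2m}$, where $F_j$ has coordinate $x/t^j$. The self-intersections are $-1,-2,\dots,-2,-1$. Blow up further, away from these curves and $Z$, until the complement of $U$ has simple normal crossings.

Take the base point $(t_0,-1)$ with $t_0>0$ small, and connect it to the neighbourhoods of $Z$ and the $F_j$ along the negative $x$-axis. We identify $a$ with the lift of $[-\infty,-1]$ from $p$ to $q$. Let $\g_j$ be the loop $|x|=t_0^{j-1/2}$ in the fibre $t=t_0$, and let $\tau_j$ be the loop $|t|=t_0$, $x=-t^j$. The group $\pi_j$ of the punctured neighbourhood of $F_j$ is generated by $\g_j$, $\g_{j+1}$ and the central element $\tau_j$. Moreover $\tau_j=\tau_{j-1}\g_j$, so $\tau_j^l=\tau_0^l\g_1^l\cdots\g_j^l$ for all $l$.

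For the block $I$, take a curve surrounding $-1$ and the two largest branch points, and lift it so as to cross $a$. Join this lift to the preimage of a thin disc around the next $s-1$ branch points, and thicken. Then $a\cup\partial I$ meets the preimage of each circle $|x|={\rm const}$, and of $[-1,0]$, boundedly often.

Put $\g=\g_1$ for $m$ odd and $\g=\g_3$ for $m$ even. This loop exchanges the sheets. The fibre of $\mathcal V$ is an induced representation, and we let $\hat w=w+\g\otimes w$ in it. An element of $\<\g_j,\g_{j+1}\>$ acts on the two components of $\hat w$ by pushing $p$ within a graph lying over $[-1,0]$ and three circles. A power of $\tau_0$ acts on each by a multitwist in $O(h)$ curves. These curves lie over circles, up to a finger move along $\g$. By Lemma \ref{l:small}, every element of $\pi_j$ therefore moves $\hat w$ by at most $Ch\e$. So $\pi_j$ fixes a vector $f_j$ within $Ch\e$ of $\hat w$.

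When $p$ is near $q$, the monodromy preserves the short arc $a$. So $u$ defines a flat section $f_Z$ near $Z$; we use $0$ where $p$ is near $q'$. It satisfies $\|f_Z\|^2\le2$ and $\<f_Z,\hat w\>\ge\<u,w\>=\|w\|^2$. Apply Lemma \ref{l:hodge} to $f_Z$ and the $\rho f_j$, with zero on all other components. For every real $\rho$ we get
$$-4m+2\rho\<f_Z,f_0\>-\rho^2\sum_j\|f_j-f_{j+1}\|^2\le0.$$
Thus $\<f_Z,f_0\>\le Ch^2\e$, and so $\|w\|^2\le Ch^2\e$.
\end{proof}

\begin{proposition}\label{p:curve}
Let $S$ have large genus $h$ and one puncture. In a unitary representation of $\Mod(S)$ without invariant vectors, let $u$ be a unit vector fixed by $\Mod(S\ssm\beta)$, where $\beta$ is a non-separating curve. If $\beta$ and $g\beta$ are disjoint with connected complement, then $\<u,gu\>\le C/h$.
\end{proposition}

\begin{proof}
Either curve can be reversed while the other is fixed. So the part of $u$ that changes sign when $\beta$ is reversed contributes nothing, and we may assume that $u=u_\beta$ depends only on the unoriented curve. Put $\lambda=\<u,gu\>$.

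On $\mathbb P^1\times\mathbb P^1$ or the first Hirzebruch surface, according to the parity of $h$, let $L$ be the ample class of genus $h$ with degree $3$ on the fibres. By Cr\'etois and Lang \cite[Theorem 1]{CL}, an ample system on a smooth toric surface has monodromy $\Mod(S_h)$ if its curves are not hyperelliptic and its adjoint class has no root. This applies to $L$, whose adjoint class has degree $1$ on the fibres.

The pairs consisting of a curve in $|L|$ and a point on it form a projective bundle over a simply connected surface. Hence, by \cite[Lemma 1.5]{No} and Zariski's hyperplane theorem, a general net of curves through a general point $p$ has monodromy $\Mod(S)$.

The class $L$ is $2$-very ample, so the singular members of the net have one node, two nodes or one cusp \cite[Prop.~2.1]{KST}. They are irreducible, since two complementary parts of a reducible member have intersection number at least $3$. The discriminant $\Delta\subset\mathbb P^2$ has degree $D$ and $k$ cusps, where \cite{KP}
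$$D=3L^2+2LK+c_2=7h+6,\qquad k=12L^2+12LK+2K^2+2c_2=24h.$$
Here $K$ and $c_2$ are the canonical class and Euler number of the surface. The curve $\Delta$ has $\nu\le D^2/2$ nodes at the binodal curves, and one more at the curve singular at $p$.

Resolve $\Delta$ to normal crossings. Its proper transform has square $D^2-4(\nu+1)-6k$. Along it use the flat section $u_\beta$, where $\beta$ is the vanishing cycle. On the exceptional curve over a binodal member use $u_\beta+u_{\beta'}$, and elsewhere use $0$. Each binodal member contributes $\|u_\beta+u_{\beta'}\|^2=2+2\lambda$ in Lemma \ref{l:hodge}. So $D^2-6k-4\le2\nu(1-\lambda)\le D^2(1-\lambda)$.
\end{proof}

\subsection{The proof of Theorem B}
We may restrict to representations without invariant vectors. Then $\theta_n$ is the supremum of $\|P_{[1,n-1]}u\|\le\|w\|$ over unit vectors $u$ fixed by the stabilizer of $a=a_1$. We first show that $\theta_n\to0$. For even $n$ this is Proposition \ref{p:arc}.

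Let $n$ be odd. As before we may assume that the boundary twist acts trivially. Close $a$ up along the boundary to form a curve $\beta$. Then $\Si_n\ssm a$ is obtained from $\Si_n\ssm\beta$ by cutting along an arc that joins two of its three boundary circles. Write $u=u'+u''$ with $u'=P_{\Si_n\ssm\beta}u$, and fix $M$.

By Proposition \ref{p:curve}, $u'$ has $M$ translates whose inner products are at most $o(1)$. By Proposition \ref{p:arc}, applied to $\Si_n\ssm\beta$, so does $u''$. The translating elements lie in $\Mod(Y)$ for a $Y$ as in Lemma \ref{l:small}, with $k$ depending only on $M$. For $s$ close to $h/C_k$ we get
$$\|w\|^2=\<u,w\>\le\|P_Yu\|+o(1)\le2M^{-1/2}+o(1).$$
Thus $\theta_n\to0$.

Now fix $s=4r+2$ with $s^2\e^2\le1/2$. Let $u$ and $u^*$ be unit vectors fixed by $G_{[2,n]}$ and $G_{[1,n-1]}$, and put $w=P_{[1,s]}u$ and $w^*=P_{[n-s+1,n]}u^*$. Then $\<u,u^*\>=\<w,w^*\>$. By Lemma \ref{l:av}(2), $\|w\|^2$ and $\|w^*\|^2$ are at most $\theta_n+\e^2/2$. They are fixed by $G_{[s+1,n]}$ and $G_{[1,n-s]}$ respectively. Telescoping in each endpoint gives
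$$\|P_{[1,n-s]}P_{[s+1,n]}-P_{[1,n]}\|\le s^2\max_{n-2s<k\le n}\theta_k.$$
Hence $\theta_n\le\frac12\max_{n-2s<k\le n}\theta_k$ once $s^2\theta_n\le1/4$. This gives exponential decay. \hfill$\square$

\section{Blow-ups and commuting actions}\label{s:blow}

From now on all \cat spaces are complete, and $\dim$ is Kleiner's geometric dimension, which is at most the covering dimension \cite[Theorem A]{Kl}. It is additive on products. A {\em blow-up} of $X$ is a pointed ultralimit of rescaled copies of $X$. A blow-up of a blow-up is a blow-up, and blow-ups do not increase dimension \cite[Lemma 11.1]{Ly}. If $\dim X=D$, some blow-up contains a Euclidean $D$-ball \cite[Theorem A]{Kl}.

Suppose that a group with finite abelianization acts with each element having bounded displacement on a $D$-flat. Then it preserves the parallel set $\R^D\times Y$. It acts on $\R^D$ by translations, hence trivially.

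The next lemma changes scale without losing a flat.

\begin{lemma}[Descent Lemma]\label{l:desc}
Let $\psi\ge0$ be convex and Lipschitz on $X$. Let $X_k$ be rescaled copies of $X$, with $\psi_k$ rescaled accordingly. Suppose that $\lim\psi_k$ vanishes on a Euclidean $D$-ball in $\lim X_k$ with centre $(z_k)$, and that $\psi_k>0$ on a ball of fixed radius about $z_k$. Then some blow-up of $X$ contains a $D$-flat such that the limit $\psi'$ of $\psi$ is at most $1$ on the flat and at least $1$ on its parallel set.
\end{lemma}

\begin{proof}
Let $\rho$ be the radius of the ball. Let $e=(e_k)$ range over the $2D$ endpoints of its coordinate axes, and let $y_k$ minimize $\psi_k+\sum_ed(\cdot,e_k)^2/2\rho$. The limit of this function has its unique minimum at the centre. So $d(y_k,z_k)\to0$, and $t_k=\psi_k(y_k)$ is positive and tends to $0$.

Rescale by $1/t_k$ about $y_k$. The segments $[y_k,e_k]$ converge to rays $\g_e$, on which $\psi'\le1$ by convexity. Let $b_e$ be their Busemann functions. Minimality gives
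$$\psi'+\sum_eb_e\ge1.$$
At $\g_e(t)$ we have $b_e=-t$ and $b_{-e}\le t$. For the other $e'$ we have $b_{e'}\le0$, since the comparison angle at $y_k$ between $e_k$ and $e'_k$ tends to $\pi/2$. So all these inequalities are equalities. Thus opposite rays form lines, and each line lies in one cross-section of the parallel set of each other line. The lines therefore span a flat. On it $\psi'\le1$ by convexity, and on its parallel set $\sum b_e=0$.
\end{proof}

\begin{proposition}\label{p:add}
Let $H_1,H_2$ be finitely generated groups with finite abelianization. Suppose that they have commuting actions on a finite-dimensional \cat space $X$ and that neither fixes a point. Then each $H_i$ acts without a fixed point on a \cat space $Y_i$, where $\dim Y_1+\dim Y_2\le\dim X$.
\end{proposition}

\begin{proof}
Let $\delta_i$ be the maximal displacement of the generators of $H_i$. Ekeland's principle gives points $x_k$ with $(\delta_1+\delta_2)(y)\ge(\delta_1+\delta_2)(x_k)-d(y,x_k)/k$ for all $y$. Projection to a sublevel set of one $\delta_i$ does not increase the other, so the same inequality holds for each $\delta_i$ separately. We may assume $\delta_2(x_k)\le\delta_1(x_k)$. Rescaling by $1/\delta_1(x_k)$ gives a blow-up $X'$ in which $\min\delta_1=1$ and $\min\delta_2=t\in[0,1]$.

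If $t=0$, let $Y_1\subset X'$ be the fixed set of $H_2$, and let $D=\dim Y_1$. A further blow-up contains a $D$-ball on which the limit of $\delta_2$ vanishes. Since $\delta_2>0$ on $X$, the Descent Lemma gives a parallel set $\R^D\times Y_2$ with the required property.

Suppose $t>0$. If a sublevel set of $\delta_1+\delta_2$ is unbounded, take an unscaled ultralimit at midpoints of long segments in it. This contains an invariant parallel set $\R\times X''$, and the lower bounds on the $\delta_i$ persist in $X''$. As the dimension has dropped, we may assume after finitely many steps that all sublevel sets are bounded. For such actions, Monod's splitting theorem \cite[Theorem 9]{Mo} gives an invariant closed convex subspace $Y_1\times Y_2$ with the product action.
\end{proof}

\section{A criterion for fixed points}\label{s:crit}

\begin{proposition}\label{p:crit}
There is $c>0$ such that the following holds for large $n$. Let $\G<G_n$ have finite index and act on a \cat space $X$ with $\dim X\le cn$. If $\G\cap gG_{[2,n]}g^{-1}$ has a fixed point for a proportion at least $n^{-2}$ of the cosets $\G g$, then $\G$ has a fixed point.
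\end{proposition}

\subsection{An expanding complex}
Fix a very large integer $m$. Let $K$ be the simplicial complex whose simplices are the sets
$$\{(ga_1,t_1),\dots,(ga_k,t_k)\},\qquad g\in G_n,\quad 1\le t_1<\dots<t_k\le m.$$
We call the $t_i$ colours. The stabilizer $G_\sigma$ of a simplex $\sigma$ is a copy of $G_{n-|\sigma|}$, and it is transitive on the extensions of $\sigma$ by any given set of colours. We only consider $|\sigma|\le n/2$, so $\G_\sigma=\G\cap G_\sigma$ has finite abelianization by Theorem \ref{C}.

Choose a random ordered triangle $(v,v',v'')$ in the link of $\sigma$ as follows: pick three distinct unused colours uniformly, then translate a triangle with those colours by a uniform element of $\G_\sigma\backslash G_\sigma$. This defines an expectation $\E$ for $\G_\sigma$-invariant functions, symmetric in the three vertices. Conditioning on $v$ gives the corresponding expectation $\E_v$ for $\sigma v=\sigma\cup\{v\}$. We abbreviate $f(v),f(v'),f(v'')$ to $f,f',f''$, and call $\E1_S$ the {\em density} of an invariant set $S$ of vertices.

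Let $f,h$ be equivariant maps from the vertices of the link to a unitary representation of $\G_\sigma$. Let $\bar f,\bar h$ be the means of their invariant components. Then, with $\theta=e^{-c_0n}$ for an absolute $c_0>0$,
\begin{equation}\label{e:mix}
|\E\<f,h'\>-\<\bar f,\bar h\>|\le\theta\,\|f\|_2\|h\|_2.
\end{equation}
For each pair of colours this is Theorem \ref{B}, applied to the representation induced up to $G_\sigma$. Requiring the colours to be distinct adds only $O(1/m)$.

In particular $\|\E_vf'-\E f\|_2\le\theta\|f\|_2$ for real $f$. Applying this again in the link of $v$, the density of $S$ in the link of a random edge is within $2\theta$ of $\E1_S$ in $L^2$.

\subsection{Rank and defect}
For a blow-up $X^\infty$, let $F^\infty_\tau$ be the limit of the fixed sets of $\G_\tau$. It may be smaller than the fixed set in the limit, which is why we keep track of it.

A {\em $\sigma$-space of rank $D$} is a \cat space $Y$ with a $\G_\sigma$-action and an equivariant isometric embedding of $\R^D\times Y$ in some $X^\infty$, the action on $\R^D$ being trivial. For $\tau\supseteq\sigma$ put $F_\tau=\{y\mid\R^D\times y\subset F^\infty_\tau\}$. We require that whenever $F_\tau\ne\emptyset$, the projection to $F_\tau^\infty$ restrict to the projection to $\R^D\times F_\tau$. Note that $D+\dim Y\le\dim X$.

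A map from the vertices of the link to $Y$ is {\em admissible} if it is equivariant and sends each $v$ into $F_{\sigma v}$. If $F_\sigma\ne\emptyset$ and $u$ is admissible, put
$$\mathcal D(u)=\min_{o\in F_\sigma}\E\,d(u,o)^2,\qquad\mathcal E(u)=\tfrac12\E\,d(u,u')^2.$$
When $\mathcal D(u)>0$, the {\em defect} of $u$ is $1-\mathcal E(u)/\mathcal D(u)$. The defect of $Y$ is the supremum of these numbers. We use four observations.

\smallskip
(a) An ultralimit of $\sigma$-spaces of rank $D$, based at points of $F_\sigma$, is again one. Its sets $F_\tau$ are the limits of the original ones.

(b) For $o\in F_\sigma$, the complete tangent cone $T_oY$ is a $\sigma$-space of rank $D$, with subcones $T_oF_\tau$. If $o$ realizes $\mathcal D(u)$, the $1$-Lipschitz map $\log_o$ does not decrease the defect of $u$. In a cone, write $2\<x,y\>=|x|^2+|y|^2-d(x,y)^2$; this is concave in each variable. Then
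\begin{equation}\label{e:cone}
\mathcal D=\E|u|^2-q^2,\qquad\mathcal D-\mathcal E=\E\<u,u'\>-q^2,
\end{equation}
where $q=q(u)=\sup\{\E\<u,\xi\>\mid\xi\in F_\sigma,\ |\xi|\le1\}$.

(c) Let $Y$ be such a cone, and let $x\in F_{\sigma v}$ be non-zero. Then $T_xY=\R\times Y'$, where $Y'$ is a $\sigma v$-space of rank $D+1$. Both $\mathcal D$ and $\mathcal E$ are additive over the factors, and $\R$ has defect at most $\theta$ by \eqref{e:mix}. So if $T_xY$ has defect greater than $\theta$, the defect of $Y'$ is at least as large.

(d) Suppose that $z\notin F_\sigma\ne\emptyset$ is fixed by $\G_\sigma$ and lies in $F_{\sigma v}$ for a set of $v$ of density $p>0$. Let $x$ be its projection to $F_\sigma$. Send those $v$ to $z$ and the rest to $x$. Then $\mathcal D=p\,d(x,z)^2$ and $\mathcal E\le(p-p^2+\theta p)\,d(x,z)^2$. So $T_xY$ has defect at least $p-\theta$.

\begin{lemma}[Median Lemma]\label{l:med}
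There are absolute constants $c_1,C_1>0$ with the following property. Let $f$ be an admissible map to a $\sigma$-space $Y$, defined on a set $S$ of density $p$, where $\theta\le c_1p^3$. Put $e=e(f)=p^{-2}\E[1_S1_S'\,d(f,f')]$. Then for some $S_1\subset S$ of density at least $c_1p$, one of the following holds.
\begin{enumerate}
\item[(i)] For each $v\in S_1$ there is $x\in F_{\sigma v}$ within $C_1e$ of $f(v)$ such that the $\sigma v$-space $T_xY$ has defect at least $c_1p$.
\item[(ii)] There is a point fixed by $\G_\sigma$ that, for each $v\in S_1$, lies in $F_{\sigma v}$ and within $C_1e$ of $f(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small absolute $\eta>0$, take $c_1\le\eta$ and $C_1\ge2\eta^{-2}$, and assume that (i) fails. Apply Ekeland's principle to $e(\cdot)$ in the metric $d_1(f,h)=p^{-1}\E[1_Sd(f,h)]$. It gives an admissible $h$ on $S$ that minimizes $e(\cdot)+\eta\,d_1(\cdot,h)$ and satisfies $e(h)+\eta\,d_1(f,h)\le e$. So for all but a proportion $2\eta$ of $v\in S$, we have $d(f(v),h(v))\le e/\eta^2$ and $T_{h(v)}Y$ has defect less than $\eta p$.

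For $v\in S$, let $Q_v$ be the density of the $v'\in S$ in its link with $h(v')=h(v)$. For the other $v'\in S$ in the link, let $\nu(v')\in T_{h(v)}Y$ be the unit vector towards $h(v')$. Put $\nu=0$ elsewhere. Varying $h$ on the orbit of $v$ gives $q(\nu)\le Q_v+\eta p$. By \eqref{e:cone} and \eqref{e:mix},
$$\E\big[1_S\,\E_v\<\nu',\nu''\>\big]\le\E[1_SQ^2]+O(\eta p^3).$$

The angles of a triangle in $Y$ sum to at most $\pi$. So for a triangle with vertices in $S$, the three terms $\<\nu',\nu''\>$ at its corners sum to at least $1$, unless $h$ is constant on it. By \eqref{e:mix}, the triangles in $S$ have probability $p^3+O(\theta)$, and those on which $h$ is constant have probability at most $\E[1_SQ^2]+\theta$. Hence
$$\E[1_SQ^2]\ge(\tfrac14-O(\eta))\,p^3.$$

Now apply \eqref{e:mix} in $\ell^2(Y)$ to the maps $1_SQ\delta_h$ and $1_S\delta_h$. Let $\mu$ be the maximum, over finite $\G_\sigma$-orbits $O\subset Y$, of the density of $h^{-1}(O)$ divided by $|O|$. We get
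$$\E[1_SQ^2]\le\mu\,\E[1_SQ]+\theta\le\mu\,(p\,\E[1_SQ^2])^{1/2}+\theta.$$
Therefore $\mu\ge0.4p$, and the maximizing orbit $O$ has at most two points. If it has one, (ii) holds.

Suppose $O=\{y,y'\}$. By \eqref{e:mix} in $\ell^2(O)$, for all but a proportion $O(\eta)$ of the $v$ with $h(v)=y$, the set $h^{-1}(y')$ has density at least $0.3p$ in the link of $v$. In particular $d(y,y')\le10e$. For each such $v$ the group $\G_{\sigma v}$ fixes $y'$. If $y'\notin F_{\sigma v}$, then (d) gives a point $x$ within $20e$ of $y$ at which the defect is at least $c_1p$. As (i) fails, $y'\in F_{\sigma v}$ for most of these $v$. So (ii) holds for the midpoint of $[y,y']$.
\end{proof}

\subsection{Increasing the rank}

\begin{lemma}\label{l:step}
There is an absolute $c_2>0$ such that if some $\sigma$-space of rank $D$ has defect at least $\lambda_0>0$, and $\theta\le c_2\lambda_0^4$, then for some $v$ there is a $\sigma v$-space of rank $D+1$ with defect at least $c_2\lambda_0$.
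\end{lemma}

\begin{proof}
Choose $\eta$ small in terms of $c_1$ and $C_1$, and $c_2$ small in terms of $\eta$. Assume that the conclusion fails.

\smallskip\noindent{\em Step 1: an extremal map.} By (a) and (b), the greatest defect $\lambda\ge\lambda_0$ among $\sigma$-spaces of rank $D$ is attained by a map $u$ to a cone $Y$, with $q(u)=0$, $\E|u|^2=1$ and $\E\<u,u'\>=\lambda$. By \eqref{e:cone}, every admissible $w$ satisfies
$$\E\<w,w'\>-\lambda\E|w|^2\le q(w)^2\le\E\,d(w,u)^2.$$
Vary $u$ on one orbit of vertices; no edge has both ends in it. The concave function $y\mapsto2\E_v\<u',y\>-\lambda|y|^2$ on $F_{\sigma v}$ cannot increase to first order at $u(v)$, so it is maximal there. Equivalently, $\lambda u(v)$ realizes $\mathcal D$ for the restriction of $u$ to the link of $\sigma v$.

In particular $\lambda|u(v)|\le\E_v|u'|$, and the right side is within $\theta$ of $\E|u|\le1$ in $L^2$. Hence $\E[|\varphi|\,|u|^2]=O(\theta/\lambda^2)$ whenever $|\varphi|\le1$ and $\|\varphi\|_2\le2\theta$.

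\smallskip\noindent{\em Step 2: neighbouring non-zero values are close.} Let $S=\{u\ne0\}$ have density $p$. For $v\in S$, the restriction of $u$ has defect at most $\eta\lambda$, by (b) and (c). So
$$\E_v\<u',u''\>-\lambda^2|u(v)|^2\le\eta\lambda\,\E_v|u'|^2.$$
Integrate over $S$. By the last estimate of Step 1, we may replace the density of $S$ in the link of $v'$ or of $v'v''$ by $p$. This gives $p\lambda-\lambda^2\le\eta\lambda p+O(\theta/\lambda^2)$. On the other hand $\lambda\le(\E|u|)^2+\theta\le p+\theta$. So both $p$ and $(\E|u|)^2$ equal $(1+O(\eta))\lambda$.

Put $f=\sqrt p\,u$. Then $\frac12\le|f|\le2$ on all but a proportion $O(\eta)$ of $S$. Also
$$\E[1_S1'_S\,d(u,u')^2]=2p-2\lambda+O(\theta/\lambda^2)=O(\eta p),$$
so $e(f)=O(\sqrt\eta)$.

\smallskip\noindent{\em Step 3: a fixed ray.} Apply the Median Lemma to $f$. In case (i) some of the points $x$ are non-zero, and (c) contradicts our assumption. So (ii) gives a fixed point $z$, with $\frac14\le|z|\le3$, and a set $S_1$ of density $p_1\ge c_1p$.

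For $v\in S_1$ we have $d(f',z)\le d(f,f')+C_1e(f)$. Pairing $1_{S_1}$ with $1_S\,d(f,z)$ in \eqref{e:mix} shows that the mean of $d(f,z)$ over $S$ is $O(\sqrt\eta)$. Hence $\E\<u,z\>>0$. Since $q(u)=0$, it follows that $z\notin F_\sigma$.

\smallskip\noindent{\em Step 4: descent.} Repeatedly delete from $S_1$ any orbit of vertices in whose links the remaining set has density less than $p_1/4$. The edges in $S_1$ have probability at least $p_1^2-\theta$, and we lose at most $p_1^2/2$. So a non-empty set $S_2$ remains. By \eqref{e:mix} it has density at least $p_1/4-\theta$.

Let $\psi$ be the function on $X$ given by the maximal displacement of generators of $\G_\sigma$, plus the sum of the distances to the fixed sets of the $\G_{\sigma v}$, where $v$ runs over orbit representatives of $S_2$. Its limit vanishes on the product of $\R^D$ with the ray through $z$. As $z\notin F_\sigma$, the Descent Lemma applies to a $(D+1)$-ball about $(0,z)$.

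Let $\R^{D+1}\times Y'$ be the resulting parallel set. A closed convex set at bounded distance from all points of a flat contains a parallel flat, and projection to it carries parallel flats to parallel flats. So $Y'$ is a $\sigma$-space of rank $D+1$ in which $F_{\sigma v}\ne\emptyset$ for $v\in S_2$. Since $\psi'\ge1$, no fixed point lies in all these sets.

Apply the Median Lemma to any admissible map $S_2\to Y'$. Case (i) contradicts our assumption. So there is a fixed point $z'$ for which $S_3=\{v\in S_2\mid z'\in F_{\sigma v}\}$ has density at least $c\lambda$. The set $B=S_2\ssm S_3$ is non-empty.

Some $v\in B$ has a link in which $S_3$ has density at least $c\lambda$. If $B$ has density at least $p_1/10$, this is immediate from \eqref{e:mix}. Otherwise \eqref{e:mix} gives $v\in B$ in whose link $B$ has density at most $p_1/10+\theta$, whereas $S_2$ has density at least $p_1/4$ there. Applying (d) to $z'$ and $\sigma v$ gives the final contradiction.
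\end{proof}

\begin{proof}[Proof of Proposition \ref{p:crit}]
Regard $X$ as a space of rank $0$ for the empty simplex. Apply the Median Lemma on the set of vertices whose stabilizers have fixed points. If $\G$ has no fixed point, we obtain a $v$-space of rank $0$ and defect at least $c_1n^{-2}$.

Let $d=\dim X\le cn$. If $c$ is small and $n$ is large, then $\theta\le c_2(c_2^dc_1n^{-2})^4$, so we may apply Lemma \ref{l:step} $d$ times. This produces a space $Y$ of rank $d$ and positive defect. It is not a point, so $\dim X\ge d+1$, which is absurd.
\end{proof}

\section{The proof of Theorem A}\label{s:A}

Let $D(n)\ge1$ be the least dimension of a \cat space on which some subgroup of finite index in $G_n$ acts without a fixed point. We claim that for large $n$,
\begin{equation}\label{e:rec}
D(n)\ge\min\{cn/2,\ 2D(\lfloor n/2\rfloor)\},
\end{equation}
where $c$ is the constant of Proposition \ref{p:crit}.

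Suppose that $\G$ acts without a fixed point on $X$, with $\dim X<cn/2$. Let $p_k$ be the proportion of cosets $\G g$ for which $\G\cap gG_Ig^{-1}$ has a fixed point, where $|I|=k$. This does not depend on $I$, since these groups $G_I$ are conjugate. We have $p_n=0$.

For $k>n/2$, apply Proposition \ref{p:crit} in each conjugate of $G_{[1,k]}$ whose intersection with $\G$ has no fixed point. This gives $p_{k-1}\le p_k+k^{-2}$. Hence $p_l<1/2$ for $l=\lfloor n/2\rfloor$. So for some $g$, neither $\G\cap gG_{[1,l]}g^{-1}$ nor $\G\cap gG_{[l+1,2l]}g^{-1}$ has a fixed point. These groups commute, and they have finite abelianization by Theorem \ref{C}. Proposition \ref{p:add} gives $\dim X\ge2D(l)$, which proves \eqref{e:rec}.

Choose $0<c'\le c/4$ so that $c'(n+1)\le1$ for the finitely many $n$ to which \eqref{e:rec} does not apply. Since $2(\lfloor n/2\rfloor+1)\ge n+1$, induction gives $D(n)\ge c'(n+1)$ for all $n$. The mapping class groups of genus $g$ with one and two boundary components are $G_{2g+1}$ and $G_{2g+2}$, and $\Mod(S_g)$ is a quotient of the first. Theorem \ref{A} follows. \hfill$\square$

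\end{document}
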